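\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Scattering of finite energy weak solutions]{On the scattering of finite energy weak solutions to defocusing Schr\"odinger equations of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove large data scattering for finite energy weak solutions of defocusing nonlinear Schr\"odinger equations in every dimension, with no upper bound on the growth of the nonlinearity. The result covers all energy-supercritical powers in $\R^3$ and exponential nonlinearities at any energy. No symmetry, weight or extra regularity is required of the data. Every limit of the truncated problems approaches a free wave in $H^s$ for all $s<1$. It also does so in the energy norm, on time average, inside each cone $|x|<R|t|$. The proof combines the hydrodynamic form of the equation, the polar factorization of the Lagrangian flow and dispersive estimates for paths of finite $p$-variation. Uniqueness is not addressed.
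\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the large time behaviour of solutions to
\begin{equation}\label{eq:NLS}
i\partial_t\psi+\tfrac12\Delta\psi=f(\psi):=g(|\psi|^2)\psi,\qquad (t,x)\in\R\times\R^d,
\end{equation}
with initial datum $\psi(0)=\psi_0$. The internal energy and the pressure associated with $g$ are
\[
G(\rho)=\int_0^\rho g(s)\de s,\qquad P(\rho)=\rho g(\rho)-G(\rho).
\]
Our hypotheses are the following.
\begin{itemize}
\item[(H1)] $g:[0,\infty)\to[0,\infty)$ is nondecreasing and $f$ is locally Lipschitz on $\C$.
\item[(H2)] $g(\rho)\le C\rho^\sigma$ for $0\le\rho\le1$, with some $\sigma>2/d$.
\item[(H3)] $G(\rho)\le\theta\rho g(\rho)$ for all $\rho\ge0$, with some $\theta<1$.
\end{itemize}
Condition (H2) makes the equation mass-supercritical at small amplitudes, and (H3) is a repulsivity condition. None of the three limits the growth of $g$ at infinity. They hold for $f(\psi)=|\psi|^{p-1}\psi$ with any $p>1+4/d$, and for positive combinations of such powers. They also hold for $g(\rho)=e^\rho-1-\rho$ if $d\ge2$ and for $g(\rho)=e^\rho-1$ if $d\ge3$.

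For energy-subcritical powers, scattering in $H^1$ is due to Ginibre and Velo \cite{GV2} for $d\ge3$, following Lin and Strauss \cite{LS}, and to Nakanishi \cite{N} for $d=1,2$. For the energy-critical power we refer to \cite{CKSTT2,V}. For exponential nonlinearities in the plane, global well-posedness and scattering were proved in \cite{CIMM,IMMN} under a bound on the energy dictated by the Moser--Trudinger inequality.

Much less is known in the supercritical regime. Smooth solutions blow up for certain dimensions and powers \cite{MRRS}. Scattering theorems such as \cite{KV} assume a bound on a critical norm, which the conservation laws do not supply. On the other hand, global weak solutions have long been available by compactness, see \cite{St,GV1} and \cite[Section 9.4]{Caz}. It is natural to ask whether these solutions, in spite of their possible singularities, become free waves as $t\to\pm\infty$. For data with $|x|\psi_0\in L^2$ one can appeal to the pseudoconformal law. For general finite energy data and arbitrary supercritical nonlinearities we know of no answer in the literature.

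The difficulty lies in the region where $|\psi|$ is large. There $f(\psi)$ cannot be treated as a perturbation, so it has to be controlled a priori and globally in time. The interaction Morawetz inequalities \cite{CKSTT1,CGT,PV} bound the space-time integral of the pressure with the weight $|x|^{-1}*|\psi|^2$ when $d\ge2$. This weight is small on a tall and narrow peak, since such a peak carries little mass. We replace it with the pointwise weight $|\psi|^{2/d}$.

We work with data $\psi_0\in H^1(\R^d)$ such that
\[
M:=\int|\psi_0|^2\de x>0,\qquad E:=\int\tfrac12|\nabla\psi_0|^2+G(|\psi_0|^2)\de x<\infty .
\]

\begin{defn}
A function $\psi\in C(\R;L^2)\cap L^\infty(\R;H^1)$ with $\psi(0)=\psi_0$ is a \emph{finite energy weak solution} if
\begin{itemize}
\item $f(\psi)\in L^1_{loc}(\R;L^1+L^2)$ and \eqref{eq:NLS} holds in the sense of distributions;
\item for every $t\in\R$,
\[
\int|\psi(t)|^2\de x=M,\qquad\int\tfrac12|\nabla\psi(t)|^2+G(|\psi(t)|^2)\de x\le E.
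\]
\end{itemize}
\end{defn}

We construct such solutions by truncation. Let $g_n(\rho)=g(\min\{\rho,n\})$, and let $\psi_n$ be the unique global solution of
\begin{equation}\label{eq:trunc}
i\partial_t\psi_n+\tfrac12\Delta\psi_n=f_n(\psi_n):=g_n(|\psi_n|^2)\psi_n,\qquad\psi_n(0)=\psi_0 .
\end{equation}
We write $U(t)=e^{it\Delta/2}$.

\begin{thm}[Main Theorem]\label{thm:main}
Let $d\ge1$, assume {\rm(H1)--(H3)}, and let $\psi_0\in H^1(\R^d)$ have finite energy. Then $\{\psi_n\}$ has subsequences that converge in $C([-T,T];L^2)$ for all $T$. The limit $\psi$ of any such subsequence is a finite energy weak solution of \eqref{eq:NLS} with the following properties.
\begin{enumerate}
\item[(i)] With a constant that depends only on $d$,
\begin{equation}\label{eq:mor}
\int_\R\int_{\R^d}|\psi|^{2/d}P(|\psi|^2)\de x\de t\le K:=C_d\,M^{1/d}\sqrt{ME}.
\end{equation}
\item[(ii)] There are $\psi_\pm\in H^1(\R^d)$ with $\|\psi_\pm\|_{L^2}^2=M$ such that
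\[
\lim_{t\to\pm\infty}\|\psi(t)-U(t)\psi_\pm\|_{H^s}=0\qquad\text{for every }s<1 .
\]
\item[(iii)] For every $R>0$, as $T\to\infty$,
\[
\frac1T\int_T^{2T}\Big(\int_{|x|<Rt}|\nabla(\psi-U(t)\psi_+)|^2\de x+\int_{\R^d}G(|\psi|^2)\de x\Big)\de t\to0,
\]
and likewise for negative times.
\item[(iv)] If $d\le3$, then $\|\psi\|_{L^{2+4/d}(\R\times\R^d)}\le C(M,E,g)$.
\end{enumerate}
\end{thm}

\begin{rem}
{\rm Properties (ii) and (iv) hold for every finite energy weak solution that satisfies \eqref{eq:mor}, however it was obtained. The whole theorem applies to any solution in $C(\R;H^1)$ that is bounded on compact time intervals. Indeed, on each such interval the solution coincides with $\psi_n$ for large $n$.}
\end{rem}

\begin{rem}
{\rm We do not prove convergence in $H^1(\R^d)$. By (iii), on time average, any energy not carried by the free wave must lie where $|x|/|t|$ tends to infinity. Whether this can happen is left open. So are the uniqueness of $\psi$ and the validity of the local conservation of momentum for $\psi$.}
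\end{rem}

Inequality \eqref{eq:mor} has the same form as Serre's compensated integrability estimate for the compressible Euler equations \cite{Se}. For $d=1$ and power nonlinearities it is contained in \cite{CGT,PV}. Serre's argument uses Brenier's theorem and requires a positive semidefinite stress tensor, a property that the quantum pressure destroys. We apply Brenier's theorem at each fixed time, and we show that the quantum pressure has a favourable sign when it is tested against the resulting convex potential.

This is done in Sections \ref{sec:polar} and \ref{sec:apriori}. In Section \ref{sec:conv} we pass to the limit in \eqref{eq:trunc}, and in Section \ref{sec:scat} we prove scattering.

\section{Preliminaries and notations}

\subsection{Notations}
Repeated indices are summed, and $A:B=A_{ij}B_{ij}$. Inequalities between symmetric matrices are meant in the sense of quadratic forms. We denote by $T_\#\mu$ the image of a measure $\mu$ under a map $T$, and we identify densities with measures. A pair $(q,r)$ is called \emph{admissible} if $2<q\le\infty$, $2\le r<\infty$ and $2/q+d/r=d/2$.

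\subsection{Schr\"odinger equations}
We use the dispersive inequality
\begin{equation}\label{eq:disp}
\|U(t)h\|_{L^r}\le C|t|^{-d(1/r'-1/2)}\|h\|_{L^{r'}},\qquad2\le r\le\infty,
\end{equation}
and, for admissible $(q,r)$, the Strichartz estimates (see \cite{Caz})
\begin{equation}\label{eq:str}
\|U(t)h\|_{L^q_tL^r_x}\le C\|h\|_{L^2},\qquad\Big\|\int U(-t)F(t)\de t\Big\|_{L^2}\le C\|F\|_{L^{q'}_tL^{r'}_x}.
\end{equation}
The next lemma is a form of the embedding $V^p\subset U^q$, see \cite{HHK}. We include its short proof.

\begin{lemma}\label{lem:var}
Let $(q,r)$ be admissible, $1\le p<q<\infty$ and $I=[t_0,t_1]$. Suppose that $\phi:I\to L^2$ satisfies
\[
\|\phi(t)-\phi(s)\|_{L^2}^p\le\omega(t)-\omega(s)\qquad(s\le t)
\]
for a continuous nondecreasing function $\omega$. With $\Omega=\omega(t_1)-\omega(t_0)$,
\[
\|U(t)\phi(t)\|_{L^q(I;L^r)}\le C\big(\|\phi(t_0)\|_{L^2}+\Omega^{1/p}\big).
\]
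\end{lemma}

\begin{proof}
Take nested partitions of $I$ into $2^j$ intervals, on each of which $\omega$ increases by $2^{-j}\Omega$. Let $\phi^j$ be the step function that equals, on each interval, the value of $\phi$ at its left endpoint. Then $\phi^j\to\phi$ uniformly in $L^2$. The difference $\phi^{j+1}-\phi^j$ has at most $2^{j+1}$ steps, each of norm at most $(2^{-j}\Omega)^{1/p}$. Applying \eqref{eq:str} to each step gives
\[
\|U(t)(\phi^{j+1}-\phi^j)(t)\|_{L^q(I;L^r)}\le C2^{j/q-j/p}\Omega^{1/p},
\]
which is summable in $j$.
\end{proof}

The hydrodynamic quantities of a wave function $\psi\in H^1$ are
\[
\rho=|\psi|^2,\qquad J=\im(\bar\psi\nabla\psi),\qquad S=\re(\nabla\bar\psi\otimes\nabla\psi).
\]
They are related by the polar decomposition of $\psi$.

\begin{lemma}[Antonelli, Marcati \cite{AM}]\label{lem:AM}
If $\psi\in H^1$, then $\sqrt\rho\in H^1$ and there is $\Lambda\in L^2$ such that $J=\sqrt\rho\,\Lambda$ and $S=\nabla\sqrt\rho\otimes\nabla\sqrt\rho+\Lambda\otimes\Lambda$.
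\end{lemma}

\subsection{Transport tools}

\begin{thm}[Brenier \cite{Br}, McCann \cite{Mc}]\label{thm:Br}
Let $\mu_0,\mu_1$ be densities on $\R^d$ with equal mass and finite second moments. There is a $\mu_0$-a.e.\ unique gradient $\nabla a$ of a convex function such that $(\nabla a)_\#\mu_0=\mu_1$. The coupling $(\mathrm{id},\nabla a)_\#\mu_0$ maximizes $\int x\cdot y\de\pi$ among all couplings $\pi$ of $\mu_0$ and $\mu_1$. Moreover $\mu_0=\mu_1(\nabla a)\det D^2a$ holds $\mu_0$-a.e.
\end{thm}

\begin{thm}[Caffarelli \cite{Ca2}; see also \cite{CP}]\label{thm:Ca}
Let $\mu_0=e^{-V}$ and $\mu_1=e^{-W}$, where $V,W$ are smooth on $\R^d$, $D^2V\le\beta I$ and $D^2W\ge\alpha I$ with $\alpha>0$. Then $\nabla a$ is Lipschitz with constant $\sqrt{\beta/\alpha}$.
\end{thm}

The conclusion persists when $W-\frac\alpha2|y|^2$ is a lower semicontinuous convex function that may take the value $+\infty$. To see this, approximate it by smooth convex functions. The corresponding maps are uniformly Lipschitz, and their limit is identified by the uniqueness in Theorem \ref{thm:Br}.

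\begin{thm}[{\cite[Proposition 8.1.8]{AGS}}]\label{thm:flow}
Let $\varrho\in C(\R;L^1)$, $\varrho\ge0$, solve $\partial_t\varrho+\diver(\varrho u)=0$, where $u\in C^1(\R\times\R^d)$ and $\varrho u\in L^\infty(\R;L^1)$. Then for $\varrho(0)$-a.e.\ $x$ the solution of $\dot X_t=u(t,X_t)$, $X_0=x$, exists for all times, and $\varrho(t)=(X_t)_\#\varrho(0)$.
\end{thm}

\section{The convex potential}\label{sec:polar}

We fix the probability density
\[
\nu(y)=c_d(1-|y|^2)_+^2 .
\]
On the open unit ball $B$ we have $\nu=e^{-W}$ with $D^2W\ge4I$. The bounded support of $\nu$ will give a bounded multiplier, and its vanishing on $\partial B$ will remove a boundary term. The differentiated Monge--Amp\`ere equation in the proof below is used in the same way by Kolesnikov \cite{Ko}.

\begin{lemma}\label{lem:pot}
Let $\varrho=e^{\ell}$ be a smooth positive density with mass $M$ and finite second moment, and assume that $\nabla\ell$ and $D^2\ell$ are bounded. Let $a$ be the convex potential with $(\nabla a)_\#\varrho=M\nu$. Then $a$ is smooth, $|\nabla a|<1$, $D^2a$ is bounded, and
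\begin{gather}
\Delta a\ge d\,(c_dM)^{-1/d}\varrho^{1/d},\label{eq:lap}\\
\int\varrho\,D^2\ell:D^2a\de x\le0 .\label{eq:sign}
\end{gather}
\end{lemma}

\begin{proof}
By Theorem \ref{thm:Ca}, $\nabla a$ is Lipschitz on $\R^d$. Since $\nu\le c_d$, the Monge--Amp\`ere equation gives $\det D^2a\ge\varrho/(c_dM)$ a.e. The inequality between the arithmetic and geometric means then yields \eqref{eq:lap}.

As $D^2a$ is bounded above, the same lower bound on the determinant shows that $a$ is locally uniformly convex. Hence $\nabla a$ is injective and open, and it takes its values in $B$. The equation
\begin{equation}\label{eq:MA}
\log\det D^2a=\ell+W(\nabla a)-\log M
\end{equation}
therefore has a locally Lipschitz right-hand side. By the interior $C^{2,\alpha}$ theory \cite{Ca1} and Schauder estimates, $a$ is smooth.

The range of $\nabla a$ is dense in $B$, so the Legendre transform $a^*$ is finite on $B$. Its subdifferential is then bounded on compact subsets of $B$. Since $x\in\partial a^*(\nabla a(x))$, the preimage under $\nabla a$ of a compact subset of $B$ is compact.

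We now prove \eqref{eq:sign}. Subscripts denote derivatives, and $(a^{kl})=(D^2a)^{-1}$. Define
\[
\mathcal Lh=a^{kl}h_{kl}-W_k(\nabla a)h_k .
\]
The cofactor matrix of $D^2a$ is divergence free, so \eqref{eq:MA} gives $\varrho\,\mathcal Lh=\partial_k(\varrho\,a^{kl}h_l)$. Thus $\mathcal L$ is formally symmetric in $L^2(\varrho)$. Differentiating \eqref{eq:MA} once and twice in a direction $e$, we find $\ell_e=\mathcal La_e$ and
\[
\ell_{ee}=\mathcal La_{ee}-\tr\big[((D^2a)^{-1}D^2a_e)^2\big]-W_{kl}(\nabla a)\,a_{ke}a_{le}\le\mathcal La_{ee}.
\]
In other words $D^2\ell\le(\mathcal La_{ij})_{ij}$. Contract this with $D^2a\ge0$ and set $h=\frac12|D^2a|^2$, a bounded function. We obtain
\begin{equation}\label{eq:point}
D^2\ell:D^2a\le a_{ij}\,\mathcal La_{ij}=\mathcal Lh-a^{kl}a_{ijk}a_{ijl}\le\mathcal Lh .
\end{equation}

Choose $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$, $\chi=1$ for $|y|\le1-\delta$, and $|D^j\chi|\le C\delta^{-j}$ for $j=1,2$. Then $\zeta=\chi(\nabla a)$ has compact support, and
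\[
\mathcal L\zeta=\chi_k(\nabla a)\,\ell_k+\chi_{kl}(\nabla a)\,a_{kl}.
\]
Consequently
\[
\int\varrho\,|\mathcal L\zeta|\de x\le C\delta^{-2}\int_{|y|>1-\delta}\nu\de y\le C\delta .
\]
By \eqref{eq:point} and the symmetry of $\mathcal L$,
\[
\int\varrho\,\zeta\,D^2\ell:D^2a\de x\le\int\varrho\,h\,\mathcal L\zeta\de x\le C\delta .
\]
Letting $\delta\to0$, dominated convergence gives \eqref{eq:sign}.
\end{proof}

\section{A priori estimates for the truncated equation}\label{sec:apriori}

Let $G_n$ and $P_n$ be the internal energy and the pressure of $g_n$. By (H1),
\[
0\le G_n\le G,\qquad P_n(\rho)=P(\min\{\rho,n\})\ge0,
\]
and $f_n$ is globally Lipschitz. Hence \eqref{eq:trunc} has a unique global solution $\psi_n\in C(\R;H^1)$, which depends continuously in $L^2$ on the datum and conserves mass and energy \cite[Section 3.3]{Caz}. In particular
\begin{equation}\label{eq:en}
\int\tfrac12|\nabla\psi_n|^2+G_n(|\psi_n|^2)\de x\le E,\qquad\|J(t)\|_{L^1}\le\sqrt{2ME}.
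\end{equation}

Throughout this section $n$ is fixed and $\rho,J,S$ are the hydrodynamic quantities of $\psi_n$. They belong to $C(\R;L^1)$, as does $P_n(\rho)$, and they satisfy
\begin{equation}\label{eq:hydro}
\partial_t\rho+\diver J=0,\qquad\partial_tJ+\diver\big(S+P_n(\rho)I-\tfrac14D^2\rho\big)=0 .
\end{equation}
These identities are obtained by mollifying \eqref{eq:trunc} in space. The limit poses no difficulty, because $f_n(\psi_n)\in L^\infty(\R;H^1)$ and
\[
\re\big(\overline{f_n(\psi_n)}\nabla\psi_n-\bar\psi_n\nabla f_n(\psi_n)\big)=-\nabla P_n(\rho).
\]

\begin{prop}\label{prop:mor}
For every $n$,
\[
\int_\R\int_{\R^d}\rho^{1/d}P_n(\rho)\de x\de t\le\frac2d\,(c_dM)^{1/d}\sqrt{2ME}=:K .
\]
\end{prop}

\begin{proof}
The argument only uses the mass and the truncated energy of the datum. By approximation in $H^1$ and Fatou's lemma we may thus assume $\psi_0\in C_c^\infty$. Testing the continuity equation with $\min\{|x|,R\}^2$ then shows that $\rho(t)$ has a finite second moment for all $t$.

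\emph{Step 1: smoothing.} Let $k(x)=c\,e^{-\sqrt{1+|x|^2}}$ have integral one, and put $k_\eps=\eps^{-d}k(\cdot/\eps)$. Then $|D^jk_\eps|\le C_{j,\eps}k_\eps$ for every $j$. A tilde will denote convolution with $k_\eps$. Set
\[
\varrho=\tilde\rho=e^\ell,\qquad u=\tilde J/\varrho,\qquad\tilde P=k_\eps*P_n(\rho).
\]
At each time $\varrho$ satisfies the hypotheses of Lemma \ref{lem:pot}, and by \eqref{eq:hydro} we have $u\in C^1(\R\times\R^d)$. Lemma \ref{lem:AM} and the Cauchy--Schwarz inequality give, for $\xi\in\R^d$,
\[
(\xi\cdot\tilde J)^2+\tfrac14(\xi\cdot\nabla\varrho)^2\le\varrho\;\xi\cdot\tilde S\xi .
\]
This says that
\[
\mathcal R:=\tilde S-\varrho\,u\otimes u-\tfrac14\varrho\,\nabla\ell\otimes\nabla\ell\ge0 .
\]
Convolving \eqref{eq:hydro} with $k_\eps$ we obtain $\partial_t\varrho+\diver(\varrho u)=0$ and
\begin{equation}\label{eq:acc}
\varrho\,(\partial_tu+u\cdot\nabla u)=-\diver\Sigma,
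\end{equation}
where
\[
\Sigma=\tilde S-\varrho\,u\otimes u+\tilde PI-\tfrac14D^2\varrho=\mathcal R+\tilde PI-\tfrac14\varrho\,D^2\ell .
\]
We have $|\nabla\varrho|\le C_\eps\varrho$ and $|\tilde J|+|\nabla\tilde J|\le C_\eps(\varrho\tr\tilde S)^{1/2}$. Therefore
\[
|\Sigma|+|\nabla\Sigma|\le C_\eps(\tr\tilde S+\tilde P+\varrho),
\]
and $\Sigma\in L^\infty(\R;W^{1,1})$.

\emph{Step 2: polar factorization of the flow.} Let $X_t$ be the flow of $u$ given by Theorem \ref{thm:flow}, and write $\varrho_0=\varrho(0)$. Almost every trajectory is of class $C^2$. By \eqref{eq:en} and \eqref{eq:acc},
\[
\|\dot X_t\|_{L^1(\varrho_0)}\le\sqrt{2ME},\qquad\|\ddot X_t\|_{L^1(\varrho_0)}=\|\diver\Sigma(t)\|_{L^1}\le C_{\eps,n} .
\]
Define
\[
\Phi(t)=\sup\Big\{\int X_t\cdot Y\,\varrho_0\de x\ :\ Y_\#\varrho_0=M\nu\Big\}.
\]
Every competitor satisfies $|Y|\le1$, so $\Phi$ is Lipschitz with constant $\sqrt{2ME}$. Let $a^t$ be the potential of Lemma \ref{lem:pot} for $\varrho(t)$. By Theorem \ref{thm:Br}, the supremum is attained at $Y_t=\nabla a^t\circ X_t$.

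Since $\Sigma(t)\in W^{1,1}$ and $\nabla a^t\in W^{1,\infty}$, we may integrate by parts in \eqref{eq:acc}. Using $\mathcal R:D^2a^t\ge0$, then \eqref{eq:sign} and \eqref{eq:lap}, we get
\begin{equation}\label{eq:force}
\begin{split}
\int\ddot X_t\cdot Y_t\,\varrho_0\de x&=\int\Sigma:D^2a^t\de x\ge\int\tilde P\,\Delta a^t\de x\\
&\ge\Pi(t):=d\,(c_dM)^{-1/d}\int\varrho^{1/d}\tilde P\de x .
\end{split}
\end{equation}

\emph{Step 3: convexity in time.} The map $Y_t$ is also a competitor at the times $t\pm h$. Hence
\begin{align*}
\Phi(t+h)-2\Phi(t)+\Phi(t-h)&\ge\int(X_{t+h}-2X_t+X_{t-h})\cdot Y_t\,\varrho_0\de x\\
&=\int_{-h}^h(h-|\tau|)\int\ddot X_{t+\tau}\cdot Y_t\,\varrho_0\de x\de\tau\\
&\ge h^2\big(\Pi(t)-e_h(t)\big),
\end{align*}
where
\[
e_h(t)=h^{-2}\int_{-h}^h(h-|\tau|)\,\|\ddot X_{t+\tau}-\ddot X_t\|_{L^1(\varrho_0)}\de\tau .
\]
By the continuity of translations in $L^1$, $e_h\to0$ in $L^1_{loc}(\R)$ as $h\to0$.

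Put $D(t)=\Phi(t)-\Phi(t-h)$, so that $|D|\le h\sqrt{2ME}$. The integral of the second difference of $\Phi$ over $[-T,T]$ equals
\[
\int_T^{T+h}D\de t-\int_{-T}^{-T+h}D\de t\le2h^2\sqrt{2ME}.
\]
Dividing by $h^2$ and letting $h\to0$ and then $T\to\infty$, we find $\int_\R\Pi\de t\le2\sqrt{2ME}$. This bound does not depend on $\eps$. As $\eps\to0$ we have $\varrho\to\rho$ and $\tilde P\to P_n(\rho)$ almost everywhere, and Fatou's lemma completes the proof.
\end{proof}

For part (iii) of the main theorem we need a propagation estimate of a known type, see \cite{N}.

\begin{prop}\label{prop:cone}
For every $R>0$ and every $n$,
\begin{equation}\label{eq:cone}
\int_1^\infty\int_{|x|<Rt}\Big|\nabla\psi_n-i\frac xt\psi_n\Big|^2\de x\,\frac{\mathrm dt}t\le C_R\big(M+\sqrt{ME}\big).
\end{equation}
The same bound holds for free waves.
\end{prop}

\begin{proof}
Let $b=\sqrt{t^2+|x|^2}$ and $y=x/t$. The quantity
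\[
\mathcal I(t)=\int\rho\,\partial_tb+J\cdot\nabla b\de x
\]
satisfies $|\mathcal I|\le M+\sqrt{2ME}$. By homogeneity, $\nabla\partial_tb=-D^2b\,y$ and $\partial_t^2b=y\cdot D^2b\,y$. Writing $Z=\nabla\psi_n-iy\psi_n$, we deduce from \eqref{eq:hydro} that
\[
\mathcal I'(t)=\int D^2b:\re(\bar Z\otimes Z)+P_n(\rho)\Delta b-\tfrac14\rho\,\Delta^2b\de x .
\]
We have $D^2b\ge t^2b^{-3}I$ and $|\Delta^2b|\le Ct^{-3}$. Integration over $t\ge1$ gives \eqref{eq:cone}. Free waves correspond to $g=0$.
\end{proof}

\section{Convergence of the approximate solutions}\label{sec:conv}

\begin{prop}\label{prop:conv}
The sequence $\{\psi_n\}$ is precompact in $C([-T,T];L^2)$ for every $T$. Each limit $\psi$ is a finite energy weak solution and satisfies \eqref{eq:mor} and \eqref{eq:cone}. Moreover, for every $\lambda>0$,
\begin{equation}\label{eq:L1}
\iint_{\{|\psi|^2>\lambda\}}|f(\psi)|\de x\de t\le\frac{K}{1-\theta}\,\lambda^{-\frac12-\frac1d}.
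\end{equation}
\end{prop}

\begin{proof}
Write $\rho_n=|\psi_n|^2$ and let $\lambda\ge1$. Where $\rho_n\le\lambda$ we have $|f_n(\psi_n)|\le g(\lambda)|\psi_n|$. On the complement we use the identity $\rho g_n(\rho)=G_n(\rho)+P_n(\rho)$, together with \eqref{eq:en} and Proposition \ref{prop:mor}:
\begin{equation}\label{eq:equi}
\int_{-T}^T\int_{\{\rho_n>\lambda\}}|f_n(\psi_n)|\de x\de t\le\lambda^{-1/2}(2TE+K).
\end{equation}
Since $L^1\subset H^{-d}$, the equation shows that $\{\psi_n\}$ is equicontinuous on $[-T,T]$ with values in $H^{-d}$. By the $H^1$ bound it is also equicontinuous with values in $L^2$. The continuity equation and \eqref{eq:en} give
\[
\int_{|x|>2R}\rho_n(t)\de x\le\int_{|x|>R}|\psi_0|^2\de x+\frac{|t|}R\sqrt{2ME}.
\]
Precompactness now follows from the theorems of Rellich and Arzel\`a--Ascoli.

Let $\psi$ be a limit. Along a subsequence $\psi_n\to\psi$ almost everywhere, and hence $f_n(\psi_n)\to f(\psi)$ almost everywhere. By \eqref{eq:equi} and Vitali's theorem this convergence holds in $L^1_{loc}$, so $\psi$ solves \eqref{eq:NLS}. Mass is conserved by the strong convergence. The energy inequality, \eqref{eq:mor} and \eqref{eq:cone} follow from Fatou's lemma and weak lower semicontinuity.

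Finally, (H3) gives $|\psi|\,|f(\psi)|\le(1-\theta)^{-1}P(|\psi|^2)$. Thus \eqref{eq:mor} implies \eqref{eq:L1}. In particular $f(\psi)\in L^\infty(\R;L^2)+L^1(\R;L^1)$.
\end{proof}

\section{Scattering}\label{sec:scat}

In this section $\psi$ is a finite energy weak solution that satisfies \eqref{eq:mor}, and therefore \eqref{eq:L1}. The profile $\phi(t)=U(-t)\psi(t)$ is bounded in $H^1$, and
\begin{equation}\label{eq:duh}
\phi(t)-\phi(s)=-i\int_s^tU(-\tau)f(\psi(\tau))\de\tau\qquad\text{in }H^{-d}.
\end{equation}
Given $0<\lambda\le1$, we split
\[
f(\psi)=F_0+F_1,\qquad F_0=f(\psi)\mathbf 1_{\{|\psi|^2\le\lambda\}} .
\]
By \eqref{eq:L1}, $F_1\in L^1(\R\times\R^d)$. This is the only information about large amplitudes that we need. We show that $\phi(t)$ converges in $L^2$, treating low and high dimensions separately.

\begin{prop}\label{prop:low}
Let $d\le4$. Put $(q,r)=(2+\frac4d,2+\frac4d)$ if $d\le3$, and $(q,r)=(\frac72,\frac{14}5)$ if $d=4$. Then
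\[
\|\psi\|_{L^q(\R;L^r)}\le C(M,E,g),
\]
and $\phi(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{prop}

\begin{proof}
Set $m=1+4/d$ and $p=1+d/2$. Define $(\tilde q,\tilde r)$ by $\tilde q'=q/m$ and $\tilde r'=r/m$. Thus $(\tilde q,\tilde r)=(q,r)$ if $d\le3$, and $(\tilde q,\tilde r)=(\frac73,\frac72)$ if $d=4$. Both pairs are admissible, $H^1\subset L^r$, and
\[
\tilde q'<p<q .
\]
For an interval $I$ we write
\[
X_I=\|\psi\|_{L^q(I;L^r)},\qquad Y_I=\|F_0\|_{L^{\tilde q'}(I;L^{\tilde r'})},\qquad Z_I=\|F_1\|_{L^1(I\times\R^d)} .
\]
These are finite when $I$ is bounded, and (H2) gives
\begin{equation}\label{eq:small}
Y_I\le C\lambda^{\sigma-2/d}X_I^m .
\end{equation}

We estimate $\phi(t)-\phi(s)$ by separating the frequencies $|\xi|\le N$ and $|\xi|>N$. For the former we use \eqref{eq:duh}, with \eqref{eq:str} for $F_0$ and the bound $\|\hat h\|_{L^\infty}\le\|h\|_{L^1}$ for $F_1$. For the latter we use the energy inequality. The result is
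\[
\|\phi(t)-\phi(s)\|_{L^2}\le CY_{[s,t]}+CN^{d/2}Z_{[s,t]}+C\sqrt E\,N^{-1}.
\]
Optimizing in $N>0$, we obtain
\begin{equation}\label{eq:incr}
\|\phi(t)-\phi(s)\|_{L^2}\le CY_{[s,t]}+C_EZ_{[s,t]}^{1/p}.
\end{equation}

Let $I=[t_0,t_1]$. Since $\tilde q'<p$, inequality \eqref{eq:incr} shows that Lemma \ref{lem:var} applies on $I$ with
\[
\omega(t)=C\,Y_I^{p-\tilde q'}\int_{t_0}^t\|F_0\|_{L^{\tilde r'}}^{\tilde q'}\de\tau+C_E\int_{t_0}^t\|F_1\|_{L^1}\de\tau .
\]
Together with \eqref{eq:small} this yields
\begin{equation}\label{eq:boot}
X_I\le C_0\sqrt M+C_1\lambda^{\sigma-2/d}X_I^m+C_2Z_I^{1/p},
\end{equation}
where $C_0,C_1,C_2$ depend only on $d,g,E$.

Fix $\lambda$ so small that
\[
C_1\lambda^{\sigma-2/d}(3C_0\sqrt M)^m\le\tfrac12C_0\sqrt M .
\]
By \eqref{eq:L1} we can divide $\R$ into at most $C(M,E,g)$ intervals on each of which $C_2Z^{1/p}\le C_0\sqrt M$. On a compact subinterval $I$ of one of them, \eqref{eq:boot} improves the bound $X_I\le3C_0\sqrt M$ to $X_I\le\frac52C_0\sqrt M$. As $X_I$ depends continuously on the endpoints of $I$, the improved bound holds on the whole interval. This proves the global estimate.

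By \eqref{eq:small} we now have $Y_\R<\infty$. Hence \eqref{eq:incr} shows that $\phi(t)$ is Cauchy in $L^2$ as $t\to\pm\infty$.
\end{proof}

In high dimensions we use the double Duhamel argument, as in \cite{CKSTT2,T}.

\begin{prop}\label{prop:high}
If $d\ge5$, then $\phi(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{prop}

\begin{proof}
We consider $t\to+\infty$. Decreasing $\sigma$, we may assume $2/d<\sigma\le1/2$. Take $\lambda=1$ and $r'=2/(1+2\sigma)\in[1,2)$. By (H2) and the conservation of mass, $F_0\in L^\infty(\R;L^{r'})$. The decay exponent in \eqref{eq:disp} is $\mu=d\sigma>2$.

Let $Q$ be a smooth Fourier cutoff to frequencies $|\xi|\lesssim N$. Since $\|(1-Q)\phi(t)\|_{L^2}\le C/N$ uniformly in $t$, it suffices to prove that $Q\phi(t)$ converges for each fixed $N$. We have $QF_1\in L^1(\R;L^2)$, so the contribution of $F_1$ to \eqref{eq:duh} converges. We are left with
\[
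A(t)=\int_0^tU(-s)QF_0(s)\de s .
\]
This function is bounded in $L^2$, because $Q\phi$ and the contribution of $F_1$ are. Testing with Schwartz functions and using \eqref{eq:disp}, we see that $A(t)$ has a weak limit $A_\infty$. Again by \eqref{eq:disp}, for $t>\tau>0$,
\begin{equation}\label{eq:far}
|\langle A_\infty-A(t+\tau),A(t-\tau)\rangle|\le C\int_{t+\tau}^\infty\int_0^{t-\tau}\frac{\mathrm ds'\de s}{(s-s')^{\mu}}\le C\tau^{2-\mu}.
\end{equation}

For $0<\delta<1$, the part of $F_0$ where $|\psi|^2\le\delta$ has $L^2_x$ norm at most $g(\delta)\sqrt M$. The remaining part lies in $L^1(\R\times\R^d)$ by \eqref{eq:L1}. Hence, for fixed $\tau$,
\[
\limsup_{t\to\infty}\|A(t\pm\tau)-A(t)\|_{L^2}\le\tau g(\delta)\sqrt M .
\]
The right-hand side tends to zero with $\delta$. We insert this into \eqref{eq:far} and then let $\tau\to\infty$, which gives $\langle A_\infty-A(t),A(t)\rangle\to0$. By weak convergence also $\langle A_\infty-A(t),A_\infty\rangle\to0$. Subtracting, $\|A_\infty-A(t)\|_{L^2}\to0$.
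\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence and (i) are contained in Proposition \ref{prop:conv}, and (iv) in Proposition \ref{prop:low}.

By Propositions \ref{prop:low} and \ref{prop:high}, $\phi(t)\to\psi_\pm$ in $L^2$ as $t\to\pm\infty$. In particular $\|\psi_\pm\|_{L^2}^2=M$. Since $\phi$ is bounded in $H^1$, we have $\psi_\pm\in H^1$, and (ii) follows by interpolation.

For (iii), let $v=U(t)\psi_+$ and $y=x/t$, and write
\[
\nabla(\psi-v)=(\nabla-iy)\psi-(\nabla-iy)v+iy(\psi-v).
\]
On $|x|<Rt$, the mean square over $[T,2T]$ of each of the first two terms is bounded by a tail of the convergent integral \eqref{eq:cone}. The third term tends to zero in $L^2(|x|<Rt)$ by (ii).

It remains to treat the internal energy. By (H3), $G\le\frac\theta{1-\theta}P$. For every $\delta>0$, \eqref{eq:mor} therefore gives
\[
\frac1T\int_T^{2T}\int G(|\psi|^2)\de x\de t\le g(\delta)M+\frac{\theta}{1-\theta}\,\frac{K}{\delta^{1/d}\,T}.
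\]
Let $T\to\infty$ and then $\delta\to0$. Negative times are handled by time reversal.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{AM} P. Antonelli, P. Marcati, On the finite energy weak solutions to a system in quantum fluid dynamics, Comm. Math. Phys. 287 (2009).
\bibitem{Br} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, Comm. Pure Appl. Math. 44 (1991).
\bibitem{Ca1} L. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation, Ann. of Math. 131 (1990).
\bibitem{Ca2} L. Caffarelli, Monotonicity properties of optimal transportation and the FKG and related inequalities, Comm. Math. Phys. 214 (2000).
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
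\bibitem{CP} S. Chewi, A.-A. Pooladian, An entropic generalization of Caffarelli's contraction theorem via covariance inequalities, C. R. Math. 361 (2023).
\bibitem{CGT} J. Colliander, M. Grillakis, N. Tzirakis, Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations, Comm. Pure Appl. Math. 62 (2009).
\bibitem{CIMM} J. Colliander, S. Ibrahim, M. Majdoub, N. Masmoudi, Energy critical NLS in two space dimensions, J. Hyperbolic Differ. Equ. 6 (2009).
\bibitem{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, Comm. Pure Appl. Math. 57 (2004).
\bibitem{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$, Ann. of Math. 167 (2008).
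\bibitem{GV1} J. Ginibre, G. Velo, The global Cauchy problem for the nonlinear Schr\"odinger equation revisited, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985).
\bibitem{GV2} J. Ginibre, G. Velo, Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations, J. Math. Pures Appl. 64 (1985).
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{IMMN} S. Ibrahim, M. Majdoub, N. Masmoudi, K. Nakanishi, Scattering for the two-dimensional NLS with exponential nonlinearity, Nonlinearity 25 (2012).
\bibitem{KV} R. Killip, M. Visan, Energy-supercritical NLS: critical $\dot H^s$-bounds imply scattering, Comm. Partial Differential Equations 35 (2010).
\bibitem{Ko} A. V. Kolesnikov, On Sobolev regularity of mass transport and transportation inequalities, Theory Probab. Appl. 57 (2013).
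\bibitem{LS} J.-E. Lin, W. Strauss, Decay and scattering of solutions of a nonlinear Schr\"odinger equation, J. Funct. Anal. 30 (1978).
\bibitem{Mc} R. McCann, A convexity principle for interacting gases, Adv. Math. 128 (1997).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, Invent. Math. 227 (2022).
\bibitem{N} K. Nakanishi, Energy scattering for nonlinear Klein--Gordon and Schr\"odinger equations in spatial dimensions 1 and 2, J. Funct. Anal. 169 (1999).
\bibitem{PV} F. Planchon, L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{Se} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{St} W. Strauss, On weak solutions of semi-linear hyperbolic equations, An. Acad. Brasil. Ci\^enc. 42 (1970).
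\bibitem{T} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007).
\bibitem{V} M. Visan, The defocusing energy-critical nonlinear Schr\"odinger equation in higher dimensions, Duke Math. J. 138 (2007).
\end{thebibliography}

\end{document}
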